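\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cD}{\overline{\mathbb D}}
\newcommand{\cP}{\overline{P}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\Hol}{{\mathcal O}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Admissible outputs and the corona problem for the bidisc}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We show that the corona theorem fails for the bidisc, and hence for
  every polydisc of dimension at least two. For any $0<\delta<1$ we
  construct holomorphic functions $f_1,f_2$ on the bidisc with
  $\delta^2 \leq |f_1|^2+|f_2|^2 \leq 1$ for which $f_1g_1+f_2g_2=1$
  has no bounded holomorphic solution.

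  The proof combines an admissibility estimate and an observability
  estimate for outputs measured on the torus. Together they force a
  hypothetical solution to behave like a holomorphic function of
  $(f_1,f_2)$ on a spherical shell. This contradicts Hartogs'
  extension theorem.
\end{abstract}

\section{Introduction}

The corona problem goes back to a question of Kakutani from 1941. For
a domain $\Omega$ it asks whether the conditions
\begin{itemize}
\item $f_1,\ldots,f_m$ are bounded and holomorphic on $\Omega$;
\item $|f_1|^2+\cdots+|f_m|^2 \geq \delta^2>0$ on $\Omega$
\end{itemize}
imply that $f_1g_1+\cdots+f_mg_m=1$ for some bounded holomorphic $g_j$.
Carleson \cite{Carl62} proved this for the disc. Cole found a Riemann
surface on which it fails, see \cite{Game78}, and there are smooth
pseudoconvex counterexamples due to Sibony \cite{Sibo87} and to Forn\ae
ss and Sibony \cite{FoSi93}. On the polydisc there are solutions in
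${\mathcal H}_p$ for every finite $p$, see Lin \cite{Lin94} and Treil
and Wick \cite{TrWi05}. On the bidisc, the existence of bounded
solutions is equivalent to an operator inequality
\cite{BaTr98,AgMc99}. However, the problem itself has remained open for
the polydisc. For a survey we refer to \cite{DKSTW14}, and for recent
work on ${\mathcal H}_p$-solutions to \cite{Xing26}.

To state our result we need some notation. By $\D$ and $\T$ we denote
the unit disc and the unit circle, and $P=\D^2$ is the bidisc, with
points $y=(z,w)$. On $\C^n$ we use the Euclidean norm, and $x\cdot
x'=\sum x_jx_j'$. A map is holomorphic on a compact set if it is
holomorphic on a neighbourhood of it. For an open set $X\subset\C^n$,
we write $\Hol(\cP,X)$ for the holomorphic maps on $\cP$ with values in
$X$. By $\B$ we denote the set of scalar functions $H$ which are
continuous on $\cP$, holomorphic in $P$, and satisfy $|H|\leq 1$.
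\begin{theorem}
  \label{T:main}
  For every $\delta\in(0,1)$ there is a holomorphic $f:P\to\C^2$ with
  $\delta\leq|f|\leq 1$ such that no bounded holomorphic $g:P\to\C^2$
  satisfies $f\cdot g=1$.
\end{theorem}
Regarding $f$ as a function of $d\geq2$ variables, we see that the
corona theorem fails on every $\D^d$ with $d\geq 2$. The preprints
\cite{KoRu21,Pate26} have announced positive answers for classes of
domains which include polydiscs. Theorem \ref{T:main} is incompatible
with those claims.

The plan of the proof resembles an argument of Zwart \cite{Zwar10}. There bounded
analytic functions are made to act on the outputs of a system.
Admissibility, supplied by a Lyapunov identity in the dissipative case,
bounds the total output energy. Exact observability turns this into a
bound on the state, see Theorem 3.4 and Corollary 3.5 of \cite{Zwar10}.
Here we place
many small copies of one map near the torus, and let each copy produce
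an output from a given $H\in\B$. A Lyapunov function shows that most of
these outputs are small (Section 2). Observability then shows that in
most copies $H$ is nearly constant along a prescribed curve (Section
3). In Section 4 we use this to glue analytic discs together. Obtaining
an obstruction from many glued discs is in the spirit of Cole's example,
and forced holomorphic extension is the obstruction in Sibony's work.

We use the two-constants theorem in the following form. Let $\Omega$ be
a bounded plane domain, $E_0\subset\Omega$ a closed disc or a circle,
and $E\subset\Omega$ compact. Then there is a $\theta>0$ such that
$\sup_E|h|\leq(\sup_{E_0}|h|)^\theta$ for all holomorphic $h$ with
$|h|\leq1$ on $\Omega$. We also use the Blaschke factors
\[
  \beta_t(z)=\frac{|t|}{t}\,\frac{t-z}{1-\bar t z},\qquad 0<|t|<1 .
\]
They tend to $1$ locally uniformly in $\D$ as $|t|\to1$. For
$\xi\in\T$ we have $\beta_{r\xi}(\xi)=-1$, and $\beta_{r\xi}\to1$
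locally uniformly on $\cD\setminus\{\xi\}$ as $r\uparrow1$.

By a {\em path} in $X$ we mean a continuous map
$F:[0,1]\times\cD^{\,d}\to X$ such that every $F(u,\cdot)$ is
holomorphic in $\D^d$.
\begin{lemma}
  \label{L:tool}
  Let $X\subset\C^n$ be a domain.
  \begin{enumerate}
  \item Any two holomorphic maps $\cD^{\,d}\to X$ are joined by a path,
    and every path is a uniform limit of polynomials in all $d+1$
    variables.
  \item For every neighbourhood $U\subset\C$ of $[0,1]$ there is a
    holomorphic $\sigma:\cD\to U$ with $\sigma(0)=0$, $\sigma(1)=1$ and
    $\sigma([0,1])=[0,1]$.
  \end{enumerate}
\end{lemma}
{\bf Proof}\/ Contract both maps radially to constants, and join the
constants in $X$. To approximate a path, dilate it, truncate its Taylor
series, and apply Weierstrass' theorem to the coefficients. For the
second part, take the conformal map $R$ from $\D$ onto a thin ellipse
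around $[0,1]$, symmetric in the real axis, with $R(0)=0$ and
$R'(0)>0$. Put $\sigma(t)=R(R^{-1}(1)t)$.
\hfill$\Box$
\medskip

Suppose that $F$ is holomorphic on $[0,1]\times\cP$ with values in $X$.
Then the same holds on $U\times\cP$ when $U$ is small. So we can fix
$\sigma$ such that for {\em every} holomorphic $q:\cP\to\cD$ the map
\begin{equation}
  \label{eq:insert}
  y\mapsto F(\sigma(q(y)),y)
\end{equation}
lies in $\Hol(\cP,X)$. It is close to $F(1,\cdot)$ where $q$ is close
to $1$, and it equals $F(0,\cdot)$ where $q=0$. We say that
(\ref{eq:insert}) is obtained by {\em inserting} $q$ in $F$. Throughout,
an automorphism of $P$ is a product of two M\"obius maps.
\begin{lemma}
  \label{L:glue}
  Let $\varphi_1,\varphi_2\in\Hol(\cP,X)$, where $X$ is a domain. Let
  $K\subset P$ be compact and $\eta>0$. Then there are
  $\varphi\in\Hol(\cP,X)$ and an automorphism $\alpha$ with
  $|\varphi-\varphi_1|\leq\eta$ and
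  $|\varphi\circ\alpha-\varphi_2|\leq\eta$ on $K$.
\end{lemma}
{\bf Proof}\/ Let the polynomial $F(u,z,w,z')$ approximate a path from
$\varphi_2(z',w)$ at $u=0$ to $\varphi_1(z,w)$ at $u=1$. Put
$\varphi=F(\sigma(\beta_r(z)^N),z,w,\beta_r(z))$ and
$\alpha(z,w)=(\beta_r^{-1}(z),w)$. Choose first $N$ large, and then $r$
close to $1$.
\hfill$\Box$

\section{Output systems and admissibility}

In this section we show that a map with a suitable zero set can be
repeated so often that most copies have a small output. An {\em
  ascending curve} is a graph $\{(z,R(z)) \mid z\in\T\}$, where $R$ is
holomorphic on $\T$ and satisfies $|R|=1$ and $zR'/R>0$ there. Graphs of
nonconstant finite Blaschke products are examples.
\begin{definition}
  \label{D:output}
  Let $G\in\Hol(\cP,\C^n)$ and $0<\ell\leq1$. An output system for $G$
  with defect $\ell$ consists of the following.
  \begin{itemize}
  \item The graph $\Delta$ of an automorphism of $\D$, a point
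    $o\in\Delta$, and a boundary point $(\xi,\xi')$ of $\Delta$, such
    that $G=0$ on $\Delta$ and $|G|\leq C|z-\xi|^2|w-\xi'|^2$ on $\cP$.
  \item A probability measure $\tau$, given by continuous densities on
    finitely many ascending curves on which $G$ vanishes, such that
    \begin{equation}
      \label{eq:defect}
      \Big|\int H\,d\tau-H(o)\Big|\leq\ell,\qquad H\in\B .
    \end{equation}
  \item Finitely many continuous functions $\kappa_j$ on the disjoint
    union of these curves, with $|\kappa_j|\leq1$ and
    $\int\kappa_j\,d\tau=0$.
  \end{itemize}
  The output of $H\in\B$ is ${\mathfrak O}H=\max_j|\int H\kappa_j\,d\tau|$.
\end{definition}
\begin{theorem}
  \label{T:adm}
  Let $G$ have an output system with defect $\ell$. Let $K\subset P$ be
  compact and $\eta>0$. Then there are finitely many automorphisms
  $\alpha_s$ and weights $\pi_s\geq0$ with $\sum\pi_s=1$ such that the
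  copies $G_s=G\circ\alpha_s^{-1}$ have the following properties.
  \begin{enumerate}
  \item For every $y\in\cP$ there is an $s$ with
    $\sum_{s'\neq s}|G_{s'}(y)|\leq\eta$.
  \item For every $s$ we have $\sum_{s'\neq s}|G_{s'}|\leq\eta$ on
    $\alpha_s(K)$.
  \item For every $H\in\B$ we have $\sum_s\pi_s\,({\mathfrak
      O}(H\circ\alpha_s))^2\leq52\,\ell$.
  \end{enumerate}
\end{theorem}
{\bf Proof}\/ {\em Step 1: normalisation.} Map both factors onto the
upper half-plane such that $o$ goes to $(i,i)$ and $(\xi,\xi')$ to
$(\infty,\infty)$. Then $\Delta$ becomes the diagonal. In the new
coordinates $\zeta=(\zeta_1,\zeta_2)$ we have
\begin{equation}
  \label{eq:decay}
  |G(\zeta)|\leq C_G(1+|\zeta|)^{-2}.
\end{equation}
An {\em arc} is a graph $\{(s,\psi(s)) \mid s\in J\}$, where $J$ is a
compact interval, $\psi$ is real analytic on $J$, and $\psi'>0$. An {\em
  arc measure} is a positive measure on finitely many arcs with bounded,
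piecewise continuous densities with respect to $ds$.

Restricting and normalising $\tau$, we obtain a probability arc measure
$\tau'$ with $\|\tau-\tau'\|\leq\ell$. Split it as
$\tau'=\sum_k\tau_k$, where each $\tau_k\neq0$ lives on an arc on which
all $\kappa_j$ have oscillation at most $\ell$. For $H\in\B$ put
\[
  D(H)=\min_{|e|\leq1}\sum_k\|\tau_k\|\,
  \Big|\frac1{\|\tau_k\|}\int H\,d\tau_k-e\Big|^2 .
\]
Let $e$ be the minimiser. Since $|\int\kappa_j\,d\tau'|\leq\ell$, we have
\[
  \Big|\int H\kappa_j\,d\tau\Big|\leq2\ell+
  \Big|\int(H-e)\kappa_j\,d\tau'\Big|\leq4\ell+\sqrt{D(H)},
\]
and so
\begin{equation}
  \label{eq:OD}
  ({\mathfrak O}H)^2\leq 2D(H)+32\,\ell .
\end{equation}

Let $\rho$ be the probability measure on $[-R,R]$ proportional to
$dt/(1+t^2)$. Choose $R\geq1$ such that $\rho$ is within $\ell$ of the
harmonic measure of $i$ in total variation, and such that $K$ and
$\mathrm{supp}\,\tau'$ lie in $\{|\zeta|\leq R\}$. The density of $\rho$
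is at most $1$. Let $L\geq4R$ be large, and put $N=\lceil4L/\ell\rceil$.

{\em Step 2: the construction.} There are $N$ rounds. Each round starts
from a finite family $(\mu_I)$ of arc measures, and replaces every member
by finitely many children. We begin with a single probability arc
measure.

Two arcs either meet in finitely many points or agree over their common
interval. So after discarding an arbitrarily small mass, we may assume
that the $\mu_I$ live on a union $\Gamma$ of finitely many pairwise
disjoint arcs. We discard at most $1/4$ in all rounds together.

Let $h>0$ be small. Consider an arc of $\Gamma$, given by $\psi$ and $J$,
on which $\mu_I$ has density $m_I$. For every $s\in hL{\mathbb Z}$ with
$J_s=[s-hR,s+hR]\subset J$ define
\[
  \alpha_s(\zeta)=(s+h\zeta_1,\ \psi(s)+h\psi'(s)\zeta_2),\qquad
  c_{I,s}=h\inf_{J_s}m_I,\qquad c_s=\sum_Ic_{I,s}.
\]
The index $s$ is understood to record the arc and the round as well. Let
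$\rho_s$ be the image of $\rho$ under $t\mapsto(s+ht,\psi(s+ht))$. The
children of $\mu_I$ are
\[
  \mu_I-\sum_sc_{I,s}\rho_s\qquad\mbox{and the measures}\qquad
  c_{I,s}\,(\alpha_s)_*\tau_k ,
\]
where zero measures are omitted. The first child is positive, because the
$J_s$ are disjoint. The total mass of the children equals $\|\mu_I\|$.

As $h\to0$ we have $\sum_sc_{I,s}\to\|\mu_I\|/L$. So for small $h$ the
numbers $c_s$ of one round add up to at least $1/(4L)$. Hence the sum $T$
of the $c_s$ over all rounds satisfies $T\geq1/\ell$. We put
$\pi_s=c_s/T$.

For small $h$ we also have, for all $H\in\B$,
\begin{equation}
  \label{eq:swap}
  \Big|\int H\circ\alpha_s\,d\tau'-\int H\,d\rho_s\Big|\leq4\ell .
\end{equation}
Indeed, the first integral is within $2\ell$ of $H(\alpha_s(i,i))$ by
(\ref{eq:defect}). Since $\psi'>0$, the function $t\mapsto
H(s+ht,\psi(s+ht))$ is holomorphic and bounded by $1$ on an upper
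half-disc whose radius tends to infinity as $h\to0$. So its value at $i$
is within $\ell+o(1)$ of the second integral. By the Schwarz lemma this
value differs from $H(\alpha_s(i,i))$ by $O(h)$. These estimates are
uniform in $s$ and $H$.

{\em Step 3: the copies are almost disjoint.} Put $\eta_L=\pi^2C_G/L^2$.
Consider the copies made in one round on one arc, and a point $\zeta$.
Leave out the copy, if there is one, at a point of $hL{\mathbb Z}$
nearest to $\mathrm{Re}\,\zeta_1$. By (\ref{eq:decay}) the other
$|G_s(\zeta)|$ add up to at most
\[
  2C_G\sum_{k\geq1}\big((k-\tfrac12)L\big)^{-2}=\eta_L .
\]
Outside any fixed neighbourhood of the arc, the sum of all of them is
$O(h)$. If $\zeta$ lies on the arc, then also the copy which was left out
tends to zero, uniformly as $h\to0$. This is because
$\alpha_s^{-1}(\zeta)=(t,t+O(hL^2))$ with $|t|\leq L/2$, and $G$ vanishes
on the diagonal.

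Hence, given a neighbourhood $U$ of $\Gamma$, the following holds for the
new copies when $h$ is small.
\begin{itemize}
\item Their moduli add up to at most $2\eta_L$ on $\Gamma$ and outside
  $U$.
\item At every point, all but one of them add up to at most $2\eta_L$.
\item On $\alpha_s(\{|\zeta|\leq R\})$, which lies in $U$, those other
  than $G_s$ add up to at most $2\eta_L$.
\end{itemize}
We claim that after $n$ rounds properties 1 and 2 hold with $3n\eta_L$ in
place of $\eta$, and that the sum of all $|G_s|$ is at most $3n\eta_L$ on
the supports of the current measures. To pass from $n$ to $n+1$, choose
$U$ disjoint from the old sets $\alpha_s(K)$, and so small that the old
copies add up to at most $(3n+1)\eta_L$ on $U$. The new supports lie in
$\Gamma$ and in the sets $\alpha_s(\mathrm{supp}\,\tau')$, and $G_s$
vanishes on $\alpha_s(\mathrm{supp}\,\tau')$. So the three items above
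give the claim. Since $3N\eta_L\to0$ as $L\to\infty$, properties 1 and 2
follow. Note that the construction does not depend on $H$.

{\em Step 4: the Lyapunov function.} Fix $H\in\B$. For a positive measure
$\nu$ put $\Phi(\nu)=|\int H\,d\nu|^2/\|\nu\|$. For every $e\in\C$ we
have
\begin{equation}
  \label{eq:lyap}
  \Phi(\nu)=2\,\mathrm{Re}\Big(\bar e\int H\,d\nu\Big)-|e|^2\|\nu\|
  +\|\nu\|\,\Big|\frac1{\|\nu\|}\int H\,d\nu-e\Big|^2 .
\end{equation}
In particular, discarding mass $m$ lowers $\Phi$ by at most $3m$. Take for
$e$ the mean of $H$ with respect to $\mu_I$, and add (\ref{eq:lyap}) over
the children $\nu$ of $\mu_I$. With (\ref{eq:swap}) this gives
\[
  \sum_\nu\Phi(\nu)\geq\Phi(\mu_I)+\sum_sc_{I,s}\big(D(H\circ\alpha_s)-8\ell\big).
\]
The sum of $\Phi$ over a family always lies in $[0,1]$. Adding over all $I$
and all rounds, we find $\sum_sc_sD(H\circ\alpha_s)\leq2+8\ell T$. Hence
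$\sum_s\pi_sD(H\circ\alpha_s)\leq10\,\ell$, and (\ref{eq:OD}) gives
property 3.
\hfill$\Box$

\section{Observability along a curve}

In this section $X\subset\C^n$ is a simply connected domain and $x\in X$.
We put
\begin{equation}
  \label{eq:hat}
  \widehat X=\{(\lambda,Y)\in\C\times\C^n \mid x+\lambda Y\in X\}.
\end{equation}
This open set contains the hyperplane $\Pi=\{\lambda=0\}$, and $\widehat
X\setminus\Pi$ is biholomorphic to $(\C\setminus\{0\})\times X$. Every
loop can be pushed off $\Pi$, and is then homotopic to a loop in
$\C\times\{0\}\subset\widehat X$. So $\widehat X$ is a simply connected
domain. The reason for introducing it is that for a map $(\lambda,Y)$ into
$\widehat X$, the map $x+\lambda Y$ equals $x$ on the whole curve
$\{\lambda=0\}$, and this survives perturbations.

We consider $\Psi=(\lambda,Y)\in\Hol(\cP,\widehat X)$ together with points
$p_1,\ldots,p_m\in P$, $m\geq 1$, at which $\lambda=0$ and
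$d\lambda\neq0$. By an {\em arbitrarily small change} we mean that the
points move as little as we wish, and that the map changes as little as we
wish on any prescribed compact subset of $P$. We first connect all the
points to one analytic disc.
\begin{lemma}
  \label{L:join}
  After an arbitrarily small change we have
  \begin{equation}
    \label{eq:factor}
    \lambda=(w-B(z))^2\,a\,b ,
  \end{equation}
  where $B$ is a nonconstant finite Blaschke product, $a$ and $b$ are
  holomorphic on $\cP$, and
  \begin{enumerate}
  \item $A(z)=a(z,B(z))$ has no zeros on $\T$ and only simple zeros in $\D$;
  \item every $p_i$ lies outside $W=\{(z,B(z)) \mid z\in\D\}$, and is joined
    to a point of $W$ by a curve in $P$ along which $a=0$ and $da\neq0$.
  \end{enumerate}
\end{lemma}
{\bf Proof}\/ {\em Step 1: reaching the boundary.} Choose $y_0\in P$ with
$\lambda(y_0)\neq0$, and insert $(1+\beta_r(w))/2$ in
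$F(u,y)=\Psi(y_0+u(y-y_0))$, with $r$ close to $1$. Then subtract a small
regular value from $\lambda$. After this arbitrarily small change,
$\lambda$ has no zeros on $\cD\times\{1\}$, and $d\lambda\neq0$ at its
zeros in $\cP$.

Let $Z_i$ be the component of $\{\lambda=0\}\cap P$ which contains $p_i$.
Its closure meets $\T\times\D$. Otherwise $w:Z_i\to\D$ would be proper,
hence onto, and the closure would meet $\cD\times\{1\}$. Near such a
boundary point the curve $\{\lambda=0\}$ has a parameter $t$ with
$z=\xi+t^k$, and $Z_i$ contains one of the sectors in which $|z|<1$. On an
edge of this sector we choose a point
\[
  b_i=(\xi_i,c_i)\in\T\times\D\qquad\mbox{with}\qquad
  \partial_w\lambda(b_i)\neq0 .
\]
We can take the $\xi_i$ distinct. Finite subsets of $\T$ are peak
interpolation sets for the disc algebra. So there is a polynomial
$c:\cD\to\D$ with $c(\xi_i)=c_i$, and there are $e_i$ in the disc algebra
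with $e_i(\xi_j)=\delta_{ij}$ and $|e_i|<1$ on $\cD\setminus\{\xi_i\}$.

{\em Step 2: a path which keeps the zeros $b_i$.} Let $h_u$ be a path of
discs in $\widehat X$ from $h_0=0$ to $h_1(z)=\Psi(z,c(z))$. The curve
$u\mapsto h_u(\xi_i)$ begins and ends in $\Pi$. Since $\widehat X$ is
simply connected, there is a continuous $Q_i:[0,1]^2\to\widehat X$ with
\[
  Q_i(u,0)=h_u(\xi_i),\qquad Q_i(u,1)\in\Pi,\qquad
  Q_i(0,\cdot)\mbox{ and }Q_i(1,\cdot)\mbox{ constant}.
\]
Replacing $Q_i$ by a Bernstein polynomial of high degree in the second
variable preserves all this. Take $\sigma$ from Lemma \ref{L:tool} such
that $Q_i([0,1]\times\sigma(\cD))\subset\widehat X$ for all $i$, and put
\[
  \tilde h_u(z)=h_u(z)+\sum_i\big[Q_i(u,\sigma(e_i(z)^N))-Q_i(u,0)\big].
\]
For large $N$ this is a path in $\widehat X$. Indeed, the $i$th term is
small except near $\xi_i$, and there $h_u(z)$ is close to $Q_i(u,0)$. The
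path runs from $h_0$ to $h_1$, and $\tilde h_u(\xi_i)\in\Pi$ for all $u$
and $i$.

We precede $\tilde h_u$ by a constant path, and continue it by
$\Psi(z,c(z)+u(w-c(z)))$. After reparametrisation this gives a path in
$\widehat X$ which ends at $\Psi$. Its first component vanishes at the
$b_i$, and vanishes identically for $u\leq1/2$. So we can write it as
$(u^2{\bf a}(u,y),{\bf Y}(u,y))$ with ${\bf a}$ continuous.

We now make four small modifications. First, approximate ${\bf a}$ and
${\bf Y}$ by polynomials. Second, subtract $\sum_i{\bf a}(u,b_i)l_i(z)$ from
${\bf a}$, where the $l_i$ are the Lagrange polynomials of the $\xi_i$.
Third, add $\Psi-({\bf a},{\bf Y})(1,\cdot)$ to $({\bf a},{\bf Y})$. Fourth,
add $\gamma(1-u)(w-c(z))$ to ${\bf a}$, where $\gamma\in\C$ is small and
avoids the curves $-\partial_w{\bf a}(u,b_i)/(1-u)$, $0\leq u<1$. The result
is a holomorphic map $F=(u^2{\bf a},{\bf Y})$ from $[0,1]\times\cP$ to
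$\widehat X$ with
\begin{equation}
  \label{eq:simple}
  F(1,\cdot)=\Psi,\qquad{\bf a}(u,b_i)=0,\qquad
  \partial_w{\bf a}(u,b_i)\neq0\qquad(0\leq u\leq1).
\end{equation}

{\em Step 3: insertion.} By (\ref{eq:simple}) there are a closed disc
$D_i\subset\D$ around $c_i$, a closed disc $N_i$ around $\xi_i$, and a
neighbourhood $U$ of $[0,1]$ with the following property. For $u\in U$ and
$z\in N_i$, the function ${\bf a}(u,z,\cdot)$ has exactly one zero in
$D_i$, which is simple and interior. We take the $N_i$ disjoint. Choose
$\sigma$ with range in $U$, and insert
\[
  q=\tfrac12\big(B_1(z)+\beta_r(w)\big),\qquad B_1=\prod_i\beta_{r\xi_i},
\]
in $F$. As $r\uparrow1$, this is an arbitrarily small change. The zero set of
$q$ is the graph of $B=\beta_r^{-1}\circ(-B_1)$, and $\sigma(q)$ is divisible
by $w-B(z)$. So the new first component has the form (\ref{eq:factor}), with
$a(y)={\bf a}(\sigma(q(y)),y)$.

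On $(N_i\cap\cD)\times D_i$ we have $\sigma(q)-\sigma((B_1(z)+1)/2)\to0$
uniformly. By Rouch\'e's theorem, for $r$ close to $1$ the zero set of $a$
there is a holomorphic graph $w=\chi_i(z)$, on which $da\neq0$. Fix a curve
in $Z_i$ from $p_i$ to a point in the interior of $(N_i\cap\D)\times D_i$.
Since $a\to\lambda$ locally uniformly in $P$, a nearby curve of regular zeros
of $a$ joins a point near $p_i$ to this graph.

The graph meets $W$ where $B_1+\beta_r\circ\chi_i=0$. For $0\leq t\leq1$ the
function $B_1+t\,\beta_r\circ\chi_i$ has no zeros on the boundary of
$N_i\cap\D$. Indeed, on $\T$ we have $|\beta_r\circ\chi_i|<1=|B_1|$, and on
the rest of the boundary both $B_1$ and $\beta_r\circ\chi_i$ are close to
$1$. Since $B_1$ has exactly one zero in $N_i\cap\D$, the graph meets $W$
once, and transversally.

Finally, subtract from $a$ a small constant which is neither in $A(\T)$ nor a
critical value of $A$. This gives the first assertion, and it preserves the
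connecting curves up to a small perturbation. If $p_i\in W$, then we move it
slightly along $\{a=0\}$.
\hfill$\Box$
\medskip

Next we construct an output which observes the values at the $p_i$. The
essential point is that the defect is much smaller than the square of the
threshold.
\begin{lemma}
  \label{L:obs}
  Let $\Psi$ and the $p_i$ be as in the conclusion of Lemma \ref{L:join}. Let
  $K\subset P$ be compact and $\eta>0$. Then there are a map $G$ with
  $x+G\in\Hol(\cP,X)$ and $|G-\lambda Y|\leq\eta$ on $K$, points $\tilde
  p_i\in P$ with $|\tilde p_i-p_i|\leq\eta$, an output system for $G$ with
  defect $\ell$, and a number $\vartheta>0$ with $\ell\leq\eta\vartheta^2$,
  such that for $H\in\B$
  \begin{equation}
    \label{eq:obs}
    {\mathfrak O}H\leq\vartheta\quad\Longrightarrow\quad
    \max_{i,j}|H(\tilde p_i)-H(\tilde p_j)|\leq\eta .
  \end{equation}
\end{lemma}
{\bf Proof}\/ {\em Step 1: fixed data.} Write $v=w-B(z)$, let
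$t_1,\ldots,t_k$ be the zeros of $A$ in $\D$, and fix $\max|t_l|<r_0<r_1<1$.
The functions $(v,a)$ are local coordinates at each $(t_l,B(t_l))$. Choose
$\rho>0$ such that they map a compact neighbourhood $N_l\subset P$ of this
point bijectively onto $\{|v|,|a|\leq5\rho\}$, and are coordinates near $N_l$.

Stop the curve of Lemma \ref{L:join} just before it first meets $W$, and
thicken it inside $\{a=0\}$. This gives a holomorphic map
\[
  \iota_i:\cD\to\{a=0,\ da\neq0,\ v\neq0\}\cap P,\qquad\iota_i(0)=p_i ,
\]
which sends some closed disc $E_i\subset\D$ into the interior of one of the
sets $N_l\cap\{|v|\leq\rho\}$.

We now choose a large integer $M$, then $r$ close to $1$, and then a small
$\eps>0$. Below, the exponents $\theta_1,\theta_2,\theta_3>0$ depend only on
the data fixed so far. The positive constants $C,c,c'$ may depend on $M$ and
$r$, but not on $\eps$ or $H$.

{\em Step 2: auxiliary discs.} Put
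\[
  B_0=\prod_{l}\frac{z-t_l}{1-\bar t_lz},\qquad S=\frac{B_0^M-r}{1-rB_0^M}.
\]
Let $z_1,\ldots,z_J$ be the zeros of the Blaschke product $S$, counted with
multiplicity. They tend to $\T$ as $r\uparrow1$. Moreover,
\begin{equation}
  \label{eq:flat}
  S'(z)/S(z)=O(|z-t_l|^{M-1})\qquad\mbox{as }z\to t_l .
\end{equation}
Put $q_j=\frac12(\beta_{z_j}(z)+\beta_{B(z_j)}(w))$. The zero set of $q_j$ is
the graph of an automorphism of $\D$, and it contains $(z_j,B(z_j))$. Let
$\Delta$ be the zero set of $q_1$ in $P$, let $o=(z_1,B(z_1))$, and let
$(\xi,\xi')$ be a boundary point of $\Delta$. We insert
\[
  q=\frac{1+\beta_{r\xi}(z)}2\cdot\frac{1+\beta_{r\xi'}(w)}2\cdot\prod_{j=1}^Jq_j
\]
in $F(u,y)=\Psi(z,B(z)+uv)$. The result is $\Psi\circ\Theta$, where
$\Theta(y)=(z,B(z)+\sigma(q)v)$. As $r\uparrow1$, the map $\Theta$ tends to
the identity locally uniformly in $P$. So $\tilde a=a\circ\Theta$ tends to $a$
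in the same sense. Furthermore, $\tilde a=a$ on $W$. Since
$v\circ\Theta=\sigma(q)v$, we obtain from (\ref{eq:factor}) that
\begin{equation}
  \label{eq:lam}
  \lambda\circ\Theta=(v\tilde a)\cdot q_1\cdots q_J\cdot\Lambda ,
\end{equation}
where $\Lambda$ is holomorphic on $\cP$ and divisible by
$v\,q_1\,(z-\xi)^2(w-\xi')^2$.

{\em Step 3: smoothing the curve $v\tilde a=0$.} We have $\tilde
a=A(z)+O(|v|)$. By Rouch\'e's theorem, the equation $v\tilde a=\eps$ has exactly
one solution $w=R_\eps(z)$ with $|v|<2\eps/|A(z)|$, provided that $z$ is in a
fixed neighbourhood of $\cD$ and $|z-t_l|\geq C\sqrt\eps$ for all $l$. This
solution is holomorphic. On a fixed annulus around $\T$ we have
$\log(R_\eps/B)=\sum d_nz^n=O(\eps)$. Put
\[
  O_\eps(z)=\exp\Big(\mathrm{Re}\,d_0+\sum_{n\geq1}(d_n+\bar d_{-n})z^n\Big),
  \qquad R=R_\eps/O_\eps .
\]
Then $O_\eps=1+O(\eps)$ on a fixed neighbourhood of $\cD$, and $|R|=1$ on $\T$.
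Since $R$ is close to $B$, its graph over $\T$ is an ascending curve, which we
call $V$. By the maximum principle, $|R|<1$ on
\[
  \D_\eps=\{z\in\D \mid |z-t_l|>C\sqrt\eps\mbox{ for all }l\}.
\]
We perturb the factors in (\ref{eq:lam}) as follows:
\begin{gather*}
  g_\eps(z,w)=(v\tilde a)(z,O_\eps(z)w)-\eps,\qquad
  q_j^\eps=\tfrac12\big(\beta_{z_j}(z)+\beta_{R(z_j)}(w)\big),\\
  \lambda_\eps=g_\eps\cdot q_1^\eps\cdots q_J^\eps\cdot\Lambda,\qquad
  G=\lambda_\eps\cdot(Y\circ\Theta).
\end{gather*}
As $\eps\to0$ we have $\lambda_\eps\to\lambda\circ\Theta$ uniformly on $\cP$.
Hence $x+G\in\Hol(\cP,X)$, and $G$ is close to $\lambda Y$ on $K$. The map $G$
vanishes on $V$, on $W$, on $\Delta$, and on the discs
$\Delta_j=\{q_j^\eps=0\}$. It also has the decay required in Definition
\ref{D:output}.

{\em Step 4: the measure.} For $H\in\B$, the function $h(z)=H(z,R(z))$ is
holomorphic in $\D_\eps$, continuous up to the boundary, and bounded by $1$.
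Let $\nu$ be the probability measure $S'\,dz/(2\pi iJS)$ on $\T$, transported to
$V$. It has a strictly positive density which does not depend on $\eps$. By the
residue theorem on $\D_\eps$ and (\ref{eq:flat}),
\begin{equation}
  \label{eq:res}
  \Big|\int H\,d\nu-\frac1J\sum_jH(y_j)\Big|\leq C\eps^{M/2},\qquad
  y_j=(z_j,R(z_j)).
\end{equation}
The point $y_j$ lies on $\Delta_j$. The function $q_j(z,B(z))$ vanishes at $z_j$
but not identically. So by Hurwitz' theorem, $\Delta_j$ meets $W$ at a point
$y_j'$ whose first coordinate tends to $z_j$.

Thus the first coordinates of $o$, $y_j$ and $y_j'$ stay in a compact subset of
$\D$. The Poisson kernels of any two points of this set are comparable. Using the
Poisson formula on $W$ and on $\Delta_j$, we find a $c>0$ such that for all
$H\in\B$
\[
  H(o)=cH(y_j')+\int H\,d\nu_j',\qquad H(y_j')=cH(y_j)+\int H\,d\nu_j''.
\]
Here $\nu_j'$ and $\nu_j''$ are positive measures with continuous densities on
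the boundaries of $W$ and $\Delta_j$. Therefore
\[
  \tau=c^2\nu+\frac1J\sum_j(\nu_j'+c\nu_j'')
\]
is a probability measure. By (\ref{eq:res}) it satisfies (\ref{eq:defect}) with
$\ell=C\eps^{M/2}$.

The density $m_V$ of $c^2\nu$, with respect to normalised arc length in $z$, is at
least some $c'>0$. For $0<|n|\leq n_0$ we put $\kappa_n=c'z^{-n}/m_V$ on $V$, and
$\kappa_n=0$ on the other curves. Here $n_0$ is so large that
\[
  \sum_{n>n_0}\big(r_1^n+(r_0/r_1)^n\big)\leq\eps^{M/8}.
\]
This completes the output system, and $\int H\kappa_n\,d\tau=c'\hat h(n)$ is a
multiple of the $n$th Fourier coefficient of $h$. We put $\vartheta=c'\eps^{M/8}$.
Then $\ell/\vartheta^2\to0$ as $\eps\to0$.

{\em Step 5: observability.} Assume that ${\mathfrak O}H\leq\vartheta$, so that
$|\hat h(n)|\leq\eps^{M/8}$ for $0<|n|\leq n_0$. For all $n\geq1$ we also have
$|\hat h(n)|\leq1$ and $|\hat h(-n)|\leq r_0^n$. Choose $\theta\in(0,1)$ with
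$r_0^{1-\theta}<r_1$, and use $\min(\eps^{M/8},r_0^n)\leq\eps^{\theta
  M/8}r_0^{(1-\theta)n}$ in the Laurent series. We obtain
\[
  |h-\hat h(0)|\leq C\eps^{\theta_1M}\qquad\mbox{on }|z|=r_1 .
\]
By the two-constants theorem we get $|h-\hat h(0)|\leq C\eps^{\theta_2M}$ on a
fixed compact neighbourhood, in $\D\setminus\{t_1,\ldots,t_k\}$, of the first
coordinates of the circles $N_l\cap\{v=0,\ |a|=2\rho\}$.

Put $\widetilde H(z,w)=\frac12\big(H(z,w/O_\eps(z))-\hat h(0)\big)$. For small
$\eps$ it is holomorphic and bounded by $1$ on any given compact subset of $P$. For
$r$ close to $1$, the functions $(v,\tilde a)$ are coordinates on $N_l$ whose range
contains $\{|v|,|\tilde a|\leq4\rho\}$. So the curve $v\tilde a=\eps$ contains an
annulus in $N_l$, parametrised by
\[
  \eps/(2\rho)\leq|v|\leq4\rho .
\]
Its inner circle lies on the graph of $R_\eps$, and tends to
$N_l\cap\{v=0,\ |a|=2\rho\}$. Hence $|\widetilde H|\leq C\eps^{\theta_2M}$ on that
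circle. On the part $|v|\leq2\rho$ of the annulus, the three circles theorem gives
\[
  \log|\widetilde H|\leq\frac{\log2}{\log(8\rho^2/\eps)}\,
  \log\big(C\eps^{\theta_2M}\big).
\]
The right-hand side tends to $-\theta_2M\log2$ as $\eps\to0$. So for small $\eps$
we have $|\widetilde H|\leq2^{-\theta_2M/2}$ on this part.

Since $da\neq0$ along $\iota_i$, there is a holomorphic $n_i:\cD\to\C^2$ with
$da(\iota_i)\,n_i=1$. We solve $\tilde a=\eps/v$ along the lines $\iota_i(t)+\C
n_i(t)$ by Rouch\'e's theorem. This gives a holomorphic map $\tilde\iota_i$ from
$\cD$ into $\{v\tilde a=\eps\}$, which is as close to $\iota_i$ as we wish when $r$
is close to $1$ and $\eps$ is small. It maps $E_i$ into the part $|v|\leq2\rho$ of
one of the annuli. By the two-constants theorem,
\[
  |\widetilde H(\tilde\iota_i(0))|\leq2^{-\theta_3M}.
\]
Let $\tilde p_i$ be the image of $\tilde\iota_i(0)$ under
$(z,w)\mapsto(z,w/O_\eps(z))$. Then $|H(\tilde p_i)-H(\tilde
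p_j)|\leq4\cdot2^{-\theta_3M}$. Since $\theta_3$ does not depend on $M$, $r$ or
$\eps$, we can choose $M$ at the outset such that this is at most $\eta$.
\hfill$\Box$
\medskip

Combining admissibility and observability, we obtain the result on which our
construction rests.
\begin{theorem}
  \label{T:ident}
  Let $(\lambda,Y)\in\Hol(\cP,\widehat X)$, and let $p_1,\ldots,p_m\in P$ be zeros of
  $\lambda$ at which $d\lambda\neq0$. Let $K\subset P$ be compact and $\eta>0$. Then
  there are $\varphi\in\Hol(\cP,X)$, finitely many automorphisms $\alpha_s$, and
  weights $\pi_s\geq0$ with $\sum\pi_s=1$, such that
  $|\varphi\circ\alpha_s-(x+\lambda Y)|\leq\eta$ on $K$ for every $s$, and
  \[
    \sum_s\pi_s\max_{i,j}|H(\alpha_s(p_i))-H(\alpha_s(p_j))|\leq\eta,\qquad H\in\B .
  \]
\end{theorem}
{\bf Proof}\/ The class $\B$ is invariant under automorphisms, and equicontinuous on
compact subsets of $P$. So arbitrarily small changes are harmless. Apply Lemmas
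\ref{L:join} and \ref{L:obs} with a small tolerance $\eta'$. Then apply Theorem
\ref{T:adm} to $G$, with a tolerance less than $\eta'$ and less than the distance from
$x+G(\cP)$ to $\C^n\setminus X$. Put $\varphi=x+\sum_sG_s$.

By property 1, $\varphi$ maps $\cP$ into $X$. By property 2, $\varphi\circ\alpha_s$ is
within $\eta'$ of $x+G$ on $K$. By property 3, the indices $s$ with ${\mathfrak
  O}(H\circ\alpha_s)>\vartheta$ have total weight at most $52\ell/\vartheta^2\leq52\eta'$.
For the other indices, (\ref{eq:obs}) applies to $H\circ\alpha_s$. So for the points
$\tilde p_i$, the sum in the theorem is at most $105\eta'$.
\hfill$\Box$

\section{The corona problem}

Theorem \ref{T:ident} identifies points at which a map takes one given value. We now
iterate it, in order to handle finitely many values.
\begin{definition}
  A diagram in a domain $X$ consists of finitely many holomorphic maps $A_j:\cD\to X$
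  and finitely many pairwise disjoint links. A link is a nonempty finite set of pairs
  $(j,t)$, $t\in\D$, for which all the points $A_j(t)$ coincide.

  An $\eta$-realisation of the diagram is a map $\varphi\in\Hol(\cP,X)$, together with a
  random family of holomorphic maps $\gamma_j:\cD\to P$ defined on a finite probability
  space, such that
  \begin{itemize}
  \item $|\varphi\circ\gamma_j-A_j|\leq\eta$ on $\cD$ for every $j$ and every outcome;
  \item for every link ${\mathcal L}$ and every $H\in\B$,
    \begin{equation}
      \label{eq:link}
      {\mathbb E}\max_{(j,t),(j',t')\in{\mathcal L}}
      |H(\gamma_j(t))-H(\gamma_{j'}(t'))|\leq\eta .
    \end{equation}
  \end{itemize}
\end{definition}
By dilation, (\ref{eq:link}) then holds for all holomorphic $H$ on $P$ with $|H|\leq1$.
\begin{theorem}
  \label{T:real}
  Every diagram in a simply connected domain $X\subset\C^n$ has an $\eta$-realisation for
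  every $\eta>0$.
\end{theorem}
{\bf Proof}\/ We use induction on the number of links, for all $n$ and $X$ at once.

Suppose that there are no links. Choose $r<1$ such that the maps $A_j(\cdot/r)$ are
holomorphic on $\cD$ with values in $X$. Take a path which passes through them at times
$u_j\in[0,1)$, and let the polynomial $F$ approximate it. Put
$\varphi(z,w)=F(\sigma(z),w)$ and $\gamma_j(t)=(z_j,rt)$, where $z_j\in[0,1)$ and
$\sigma(z_j)=u_j$.

Now let ${\mathcal L}$ be a link with common value $x$, and form $\widehat X$ as in
(\ref{eq:hat}). For each $j$ choose an entire function $\lambda_j$ whose zeros are exactly
the $t$ with $(j,t)\in{\mathcal L}$, all simple, and which equals $1$ at every $t$ for which
$(j,t)$ belongs to another link. A polynomial times the exponential of a polynomial will do.
The maps
\[
  \widehat A_j=\big(\lambda_j,\ (A_j-x)/\lambda_j\big),
\]
together with the other links, form a diagram in the simply connected domain $\widehat X$.
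By induction it has an $\eta'$-realisation $(\lambda,Y)$, $(\gamma_j)$, with $\eta'$ as small
as we wish. In what follows, $C$ depends only on the $\widehat A_j$ and on ${\mathcal L}$.

We have $|(x+\lambda Y)\circ\gamma_j-A_j|\leq C\eta'$. For $(j,t)\in{\mathcal L}$, Rouch\'e's
theorem gives a simple zero $\tilde t$ of $\lambda\circ\gamma_j$ with $|\tilde t-t|\leq
C\eta'$. Then $d\lambda\neq0$ at $\gamma_j(\tilde t)$. Moreover, by the Schwarz lemma,
$|H(\gamma_j(\tilde t))-H(\gamma_j(t))|\leq C\eta'$ for all $H\in\B$.

Apply Theorem \ref{T:ident} with tolerance $\eta'$. For the $p_i$ we take all points
$\gamma_j(\tilde t)$, and for $K$ the union of all $\gamma_j(\cD)$, in both cases over all
outcomes. Choose $s$ with probability $\pi_s$, independently of $(\gamma_j)$, and consider
$\varphi$ with the family $(\alpha_s\circ\gamma_j)$. For ${\mathcal L}$, the estimate
(\ref{eq:link}) with bound $C\eta'$ follows from Theorem \ref{T:ident}. For the other links it
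follows from the induction hypothesis, applied to $H\circ\alpha_s$. So we have a
$C\eta'$-realisation.
\hfill$\Box$
\medskip

From now on $X=\{x\in\C^2 \mid \delta<|x|<1\}$. This shell is simply connected.
\begin{lemma}
  \label{L:hartogs}
  For every $C>0$ there are a diagram in $X$ and an $\eps>0$ with the following property.
  There are no holomorphic maps $g_j:\D\to\C^2$ such that $|g_j|\leq C$, $|A_j\cdot
  g_j-1|\leq\eps$, and $|g_j(t)-g_{j'}(t')|\leq\eps$ whenever $(j,t)$ and $(j',t')$ lie in one
  link.
\end{lemma}
{\bf Proof}\/ Let $X'$ be a concentric open shell with closure in $X$. Let $Q$ be the set of its
points with coordinates in ${\mathbb Q}+i{\mathbb Q}$, and let $\rho>0$ be rational and smaller
than the distance from $X'$ to $\partial X$. Consider the countably many discs $t\mapsto
x+(\rho t,0)$ and $t\mapsto x+(0,\rho t)$ with $x\in Q$. On each of them, mark the parameters
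$t\in\D\cap({\mathbb Q}+i{\mathbb Q})$. Exhaust the discs and the marked points by finite
subfamilies. Grouping the marked points by their image, we obtain a sequence of diagrams.

If the lemma fails for $C$, then the $N$th diagram admits maps $g_j$ with $\eps=1/N$. By Montel's
theorem and a diagonal argument, we obtain holomorphic maps $g_j$ for all the discs, with
$|g_j|\leq C$ and $A_j\cdot g_j=1$, which agree at marked points with the same image. They define
a function $g$ on $Q$.

By Cauchy's estimates $g$ is locally Lipschitz in each variable, with a uniform constant. So it
extends continuously to $X'$. The extension is holomorphic on the horizontal and vertical lines
through points of $Q$, hence by continuity on all such lines, and hence on $X'$. By Hartogs'
theorem it extends holomorphically to the ball bounded by the outer sphere of $X'$. The identity
$x\cdot g(x)=1$ persists there, which is impossible at $x=0$.
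\hfill$\Box$
\medskip

\noindent{\bf Proof of Theorem \ref{T:main}}\/ For $n\in{\mathbb N}$, take the diagram and the
number $\eps_n$ which Lemma \ref{L:hartogs} gives for $C=n$. Let $\varphi_n$, $(\gamma_j)$ be an
$\eta$-realisation, and let $K_n\subset P$ be the union of all its discs. We claim that for small
$\eta$ there is no holomorphic $g:P\to\C^2$ with
\begin{equation}
  \label{eq:no}
  |g|\leq n\ \mbox{ on }P,\qquad|\varphi_n\cdot g-1|\leq\eps_n/2\ \mbox{ on }K_n .
\end{equation}
Indeed, apply (\ref{eq:link}) to both components of $g/n$, and add over the $k$ links. For some
outcome, the maps $g_j=g\circ\gamma_j$ then differ by at most $2nk\eta$ on every link. Furthermore,
$|A_j\cdot g_j-1|\leq\eps_n/2+n\eta$. For small $\eta$ this contradicts Lemma \ref{L:hartogs}.

Using Lemma \ref{L:glue} repeatedly, we choose maps $f^{(n)}\in\Hol(\cP,X)$ and automorphisms
$\alpha_n$ with $|f^{(n)}\circ\alpha_n-\varphi_n|\leq\eps_n/(4n)$ on $K_n$. At each step we make the
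change so small on a large compact set that the sequence converges locally uniformly, and that the
changes after step $n$ add up to at most $\eps_n/(4n)$ on $\alpha_n(K_n)$. The limit $f$ is
holomorphic and satisfies $\delta\leq|f|\leq1$. Moreover,
\[
  |f\circ\alpha_n-\varphi_n|\leq\eps_n/(2n)\qquad\mbox{on }K_n .
\]
Suppose that $f\cdot g=1$ with $g$ holomorphic and $|g|\leq n$. Then $g\circ\alpha_n$ satisfies
(\ref{eq:no}), which is impossible.
\hfill$\Box$
\medskip

We end with a consequence for functional calculus. By the Toeplitz corona theorem for the bidisc
\cite{BaTr98,AgMc99}, the equation $f\cdot g=1$ has a bounded holomorphic solution if there is a
$c>0$ such that
\[
  f_1(T)f_1(T)^*+f_2(T)f_2(T)^*\geq cI
\]
for all commuting pairs $T$ of strict contractions on Hilbert space. So for the $f$ of Theorem
\ref{T:main} there is no such $c$. For a single contraction, Carleson's theorem and von Neumann's
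inequality always turn a pointwise lower bound into a uniform operator lower bound. For commuting
pairs the calculus is still contractive, by And\^o's theorem, but this property is lost.

\end{document}
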